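\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[Fourier decay and maximal averages]{Fourier decay and maximal averages over hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a smooth, non-negative, compactly supported density on a smooth hypersurface in $\R^n$, with Fourier decay of order $\gamma\le 1/2$. A conjecture of Stein and Iosevich--Sawyer predicts that the maximal average over the dilates of $\mu$ is bounded on $L^p$ for $p>1/\gamma$. We prove boundedness for $p>1/\gamma+1/6$, in every dimension and with no further hypothesis on the surface.

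The main ingredient is a volume bound for moving families of caps with high order contact. We also show that, for general measures, no rate of decay below $1/2$ implies boundedness for any finite $p$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Maximal averages over hypersurfaces}
To a finite, positive, compactly supported measure $\mu$ on $\R^n$ we associate the operator
\[
 \cM_\mu f(x):=\sup_{t>0}\Big|\int f(x+ty)\,\ud\mu(y)\Big|,\qquad f\in C_c(\R^n).
\]
We call $\mu$ \emph{surface-carried} if $n\ge2$ and $\mu$ has a non-negative $C_c^\infty$ density with respect to surface measure on a smooth hypersurface $S$. The model case is the sphere, treated by Stein \cite{Stein} and Bourgain \cite{Bourgain}.

A basic question about such operators is how far Knapp examples determine their $L^p$ range. Hickman and Zahl \cite{HZ} conjectured that they do so for the multiparameter spherical maximal function, and proved this in $\R^3$. Their conjecture has since been settled in higher dimensions by Chen \cite{Chen} and by Lee, Lee and Oh \cite{LLO}. The corresponding question for a single dilation parameter and an arbitrary, degenerate hypersurface is much older. It is usually phrased in terms of the estimate
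\begin{equation}\label{eq:decay}
 |\widehat\mu(\xi)|\le C(1+|\xi|)^{-\gamma}.
\end{equation}
If $\gamma>1/2$, then \eqref{eq:decay} implies that $\cM_\mu$ is bounded for $p>1+1/(2\gamma)$, for any measure \cite{RdF}. For slower decay the following is expected; see \cite{IS,IKM,Greenblatt}.

\begin{conjecture}[Stein, Iosevich--Sawyer]\label{conj}
If a surface-carried measure $\mu$ satisfies \eqref{eq:decay} with $0<\gamma\le1/2$, then $\cM_\mu$ is bounded on $L^p(\R^n)$ for all $p>1/\gamma$.
\end{conjecture}

\subsection{The main result}
For $0<\gamma\le1/2$ define
\[
 p(\gamma):=\frac1\gamma+\min\Big\{\frac16,\ \frac14\Big(\frac1\gamma-2\Big)\Big\}.
\]

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $0<\gamma\le 1/2$. If a surface-carried measure $\mu$ on $\R^n$ satisfies \eqref{eq:decay}, then $\cM_\mu$ is bounded on $L^p(\R^n)$ for all $p>p(\gamma)$.
\end{theorem}

This falls short of Conjecture~\ref{conj} when $\gamma<1/2$, but by at most $1/6$ in the exponent, whatever the dimension. No convexity, analyticity or transversality is assumed.

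The case $\gamma=1/2$, which is Stein's part of the conjecture, is due to Oh \cite{Oh}. For $\gamma<1/2$, sharp results are known for transversal surfaces in $\R^3$ by the work of Ikromov, Kempe and M\"uller \cite{IKM}. In higher dimensions they are known for special classes, such as convex hypersurfaces of finite type \cite{NSW,ISS} and hypersurfaces that are non-degenerate with respect to their Newton polyhedron \cite{Greenblatt}; see also \cite{IT}. For general hypersurfaces, earlier work gives boundedness for some finite $p$ \cite{SS,Oh}, or for $p$ larger than the order of contact with tangent planes \cite{Manna}. That order can be as large as $(n-1)/\gamma$, as the graph of $|y|^k$ shows. We know of no earlier range that depends on $\gamma$ alone.

The proof uses \eqref{eq:decay} only through the slab condition
\begin{equation}\label{eq:slab}
 \mu\{y:\dist(y,H)\le\rho\}\le C\rho^\gamma\qquad\text{for all affine hyperplanes $H$ and all $\rho>0$.}
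\end{equation}
To deduce \eqref{eq:slab} from \eqref{eq:decay}, majorise $\chi_{[-1,1]}$ by a non-negative Schwartz function and apply Fourier inversion. Slabs are precisely the Knapp examples for this problem, and we obtain the following answer to the question above.

\begin{corollary}\label{cor}
Let $\mu$ be surface-carried, and suppose that no affine tangent plane to $S$ at a point of $\supp\mu$ contains the origin. Let $h$ be the infimum of those $1/\gamma$ for which \eqref{eq:slab} holds, and let $p_c$ be the infimum of those $p$ for which $\cM_\mu$ is bounded on $L^p$. If $h\ge2$, then $h\le p_c\le h+1/6$.
\end{corollary}

Some geometric hypothesis on $\mu$ is indispensable in Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:counter}
For all $n\ge1$ and $0<\gamma<1/2$, there is a compactly supported, absolutely continuous probability measure on $\R^n$ which satisfies \eqref{eq:decay} and for which $\cM_\mu$ is unbounded on $L^p(\R^n)$ for every $p<\infty$.
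\end{theorem}

\subsection{A discretised estimate}\label{sec:discretised}
Put $d:=n-1$. Taylor approximation reduces Theorem~\ref{thm:main} to a statement about graphs of polynomials. Let $\phi,\psi$ be real polynomials on $\R^d$ of degree at most $D$, with coefficients bounded by $B$, and let $\ud\nu:=|\psi|\,\ud y$. For an affine function $a$ and $\rho>0$, define the \emph{cap}
\[
 \Omega(a,\rho):=\{y\in[-5,5]^d:|\phi(y)-a(y)|\le\rho\}.
\]
Given $K\ge1$, we say that the \emph{cap condition holds above scale $\delta$} if
\begin{equation}\label{eq:cap}
 \nu(\Omega(a,\rho))\le K\rho^\gamma\qquad\text{for all affine $a$ and all $\rho\ge\delta$.}
\end{equation}

\begin{theorem}[Cap decomposition]\label{thm:discretised}
Let $p:=p(\gamma)$, $0<\eta<1$ and $0<\delta<1/2$, and suppose \eqref{eq:cap} holds. Then $[0,1]^d$ can be partitioned into $O(\log\delta^{-1})$ semi-algebraic sets $X$ of complexity $O(1)$, each of which satisfies
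\begin{equation}\label{eq:discretised}
 \nu\big(X\cap\Omega(a,\delta)\big)^2\,\nu(X)^{p-2}\lesssim K^p\delta^{1-\eta}
\end{equation}
for all affine $a$ with coefficients bounded by $B$. The implicit constants depend only on $d,D,B,\gamma$ and $\eta$.
\end{theorem}

At frequency $\delta^{-1}$, the part of the maximal operator lying over $X$ has $L^2$ norm controlled by $\delta^{-1/2}\sup_a\nu(X\cap\Omega(a,\delta))$ and $L^\infty$ norm controlled by $\nu(X)$. Thus \eqref{eq:discretised} gives an $L^p$ bound with a small power loss. As in \cite{HZ}, the loss is removed by interpolating with a Fourier analytic estimate.

\subsection{Methodology}
Interpolating between $L^2$ and $L^\infty$ on pieces of the surface is a classical strategy \cite{SS,NSW,IKM}. The pieces are usually described through the curvature, through convexity or by resolution of singularities. We instead group points according to the size of the largest cap through them.\medskip

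\noindent\textit{Moving caps.} A piece $X$ is swept out by a family of caps $\Omega(a_u,\delta)$ of roughly equal size. Suppose it takes $m$ of them to fill $X$, and that $X$ lies in a single cap of height $\sigma\delta$. If $\sigma\le m^2$, then \eqref{eq:cap} already gives \eqref{eq:discretised} with $p=1/\gamma$. The difficulty is therefore \emph{higher order contact}, where $\sigma=m^s$ with $s>2$. We parametrise the family by polynomials using the Yomdin--Gromov lemma, which Katz and Rogers \cite{KR} used in a similar way for families of tubes.\medskip

\noindent\textit{Higher order contact forces thinness.} The derivatives of $\phi-a_u$ with respect to $u$ are affine functions of $y$, and the $i$th derivative has size $O(m^i\delta)$ on the cap. Differentiating a moving singularity in its parameter is an idea of Ein, K\"uchle and Lazarsfeld \cite{EKL}. A Wronskian argument shows that the derivatives of order $i<s$ are quantitatively independent. This confines each cap to a box of volume at most $m^{-s(s-1)/2}$, so that $m$ is only a small power of $\nu(X)^{-1}$.\medskip

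\noindent\textit{Thickening.} The set $X$ is then very thin, and a noticeably larger neighbourhood of it still fits in the cap of height $\sigma\delta$. Applying \eqref{eq:cap} to this neighbourhood improves the bound for $\nu(X)$. The constant $1/6$ comes from balancing these two gains.\medskip

The families responsible for the loss resemble thin neighbourhoods of non-degenerate curves. We expect that removing it requires input like the helical maximal estimates of \cite{GOS}, which we do not use.

\subsection*{Notational conventions}
The notation $U\lesssim V$, or $U=O(V)$, means $|U|\le CV$, and $U\sim V$ means $U\lesssim V\lesssim U$. In \S\ref{sec:families} and \S\ref{sec:volume}, constants depend only on $d,D,B,\gamma,\eta$, and all polynomials have degree $O(1)$. For a polynomial $g$, possibly vector-valued, $\|g\|$ is its supremum over the unit cube $[0,1]^N$ in its variables. Recall that $\|\nabla g\|\lesssim\|g\|$. For a matrix $M$, we write $\Lambda^kM$ for the vector of its $k\times k$ minors, with $\Lambda^0M:=1$. Thus $|\Lambda^kM|$ is comparable to the product of the $k$ largest singular values of $M$.

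\subsection*{Structure of the article}
Section~\ref{sec:families} reduces Theorem~\ref{thm:discretised} to an inequality for polynomial families of caps, which is proved in \S\ref{sec:volume}. Theorem~\ref{thm:main} is derived in \S\ref{sec:Fourier}. The appendix contains the lower bound in Corollary~\ref{cor} and the proof of Theorem~\ref{thm:counter}.

\section{Parametrisation and families of caps}\label{sec:families}

\subsection{Polynomial parametrisations}
A semi-algebraic set has complexity $O(1)$ if it is described by $O(1)$ polynomial inequalities of degree $O(1)$. A map has complexity $O(1)$ if its graph does. By the Tarski--Seidenberg theorem \cite{BCR}, a set defined from such sets by a first order formula of bounded length again has complexity $O(1)$.

We use the Yomdin--Gromov lemma \cite{Gromov,Burguet} in the following form. Let $Z\subset[-1,1]^N$ be semi-algebraic of dimension at most $d$, and let $L\in\mathbb N$. Then $Z$ is the union of the images of boundedly many $C^L$ maps $(0,1)^d\to Z$ whose derivatives up to order $L$ are bounded by $1$. The number of maps depends only on $N$, $L$ and the complexity of $Z$.

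From now on $L:=\lceil2/\eta\rceil$.

\begin{lemma}\label{lem:param}
Let $X\subseteq[0,1]^d$ satisfy $\nu(X)>0$, and let $\Gamma\colon X\to\R^N$ be semi-algebraic, with $N$, $\sup|\Gamma|$ and the complexity all $O(1)$. There is a polynomial map $(Y,G)\colon[0,1]^d\to\R^d\times\R^N$ of degree less than $L$ such that:
\begin{enumerate}[i)]
\item $Y(0)\in X$ and $G(0)=\Gamma(Y(0))$;
\item every value of $(Y,G)$ lies within $O(\delta^2)$ of the graph of $\Gamma$;
\item $|\psi(Y(0))\det DY(0)|\gtrsim\delta^{d\eta}\nu(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover the graph by $O(1)$ maps $(\tilde Y,\tilde G)$ with $C^L$ norm $O(1)$. By the area formula, for one of these maps there is a point $v_0$ at which $|\psi(\tilde Y)\det D\tilde Y|\gtrsim\nu(X)$. Choose a cube in $(0,1)^d$ of side $\delta^\eta/4$ with a vertex at $v_0$. On this cube the map differs from its Taylor polynomial of degree $L-1$ at $v_0$ by $O(\delta^{\eta L})=O(\delta^2)$. Rescale the cube to $[0,1]^d$, sending $v_0$ to $0$.
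\end{proof}

\subsection{Reduction to families of caps}

\begin{definition}
A \emph{family of caps at scale $\epsilon$} consists of a polynomial map $F\colon[0,1]^d\times[0,1]^e\to\R^d$, where $d\le e=O(1)$, and affine functions $a_u$ depending polynomially on $u\in[0,1]^d$, such that all coefficients are $O(1)$ and
\[
 |\ell_u(F(u,w))|\le\epsilon\quad\text{for all $(u,w)$,}\qquad\text{where }\ell_u:=\phi-a_u.
\]
We attach to the family the quantities
\[
 \alpha:=\|\Lambda^dD_wF\|,\quad \omega:=\|\Lambda^dDF\|,\quad \sA:=\|\psi\circ F\|\,\alpha,\quad \sW:=\|\psi\circ F\|\,\omega.
\]
\end{definition}

One should think of $\sA$ as the $\nu$-measure of one cap and of $\sW$ as the $\nu$-measure of their union. The heart of the paper is the following bound.

\begin{proposition}\label{prop:key}
Let $0<\epsilon<1$ and $p:=p(\gamma)$, and suppose the cap condition holds above scale $\epsilon$. Every family of caps at scale $\epsilon$ with image in $[-3,3]^d$ satisfies
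\[
 \sA^2\sW^{p-2}\lesssim K^p\epsilon^{1-\eta}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:discretised}]
We may assume that $\delta$ and $\eta$ are small. Call $(E,a)$ \emph{admissible at $y\in[0,1]^d$} if:
\begin{itemize}
\item $E\colon[0,1]^d\to[-2,2]^d$ is a polynomial map of degree less than $L$ with $E(0)=y$;
\item $a$ is affine, with coefficients bounded by $B+\|\phi\|$;
\item $\|(\phi-a)\circ E\|\le2\delta$.
\end{itemize}
The admissible pairs form a non-empty compact set. Let $V(y)$ be the maximum of $|\psi(y)\det DE(0)|$ over this set, and let $(E_y,a_y)$ be the maximiser with lexicographically least coefficients. These are bounded semi-algebraic functions of $y$, of complexity $O(1)$. Partition $[0,1]^d$ into
\[
 X_0:=\{V\le\delta\},\qquad X_i:=\{2^{i-1}\delta<V\le2^i\delta\}\quad(1\le i\lesssim\log\delta^{-1}).
\]

Let $a$ have coefficients bounded by $B$. If $X_i\cap\Omega(a,\delta)$ has positive measure, apply Lemma~\ref{lem:param} to it with $\Gamma=0$. By ii), the pair $(Y,a)$ is admissible at the point $Y(0)\in X_i$. So iii) gives
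\begin{equation}\label{eq:small caps}
 \nu(X_i\cap\Omega(a,\delta))\lesssim\delta^{-d\eta}\,2^i\delta.
\end{equation}
This proves \eqref{eq:discretised} for $X_0$.

Now let $i\ge1$ and $\nu(X_i)>0$. Apply Lemma~\ref{lem:param} to $X_i$, where $\Gamma(y)$ lists the coefficients of $E_y-y$ and of $a_y$. We obtain $Y(u)$, together with maps $\tilde E_u$ that vanish at $0$ and affine functions $\tilde a_u$, all depending polynomially on $u$. By ii), the map
\[
 F(u,w):=Y(u)+\tilde E_u(w)
\]
and the functions $\tilde a_u$ form a family of caps at scale $3\delta$ with image in $[-3,3]^d$. Evaluating at $(u,w)=(0,0)$ and using i) and iii), we find
\[
 \sA\ge V(Y(0))>2^{i-1}\delta,\qquad \sW\gtrsim\delta^{d\eta}\nu(X_i).
\]
By \eqref{eq:small caps} and Proposition~\ref{prop:key}, the left-hand side of \eqref{eq:discretised} is $O(K^p\delta^{1-(pd+1)\eta})$. It remains to rename $\eta$.
\end{proof}

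\section{Volume bounds for families of caps}\label{sec:volume}

\subsection{Generic points}
By compactness, a product of $O(1)$ scalar polynomials of norm $1$ has norm $\gtrsim1$. Hence, given $O(1)$ polynomials, there is a point of the unit cube at which each has size comparable to its norm. We call such a point \emph{generic}. It is always chosen for all the polynomials that appear in the argument at hand.

Fix a family of caps at scale $\epsilon$ with $\alpha>0$, and define
\[
 m:=\frac\omega\alpha\ge1,\qquad r:=\frac{\alpha}{\|\Lambda^{d-1}D_wF\|},\qquad R:=\frac{\omega}{\|\Lambda^{d-1}DF\|}.
\]
At a generic point, $r$ and $R$ are comparable to the $d$th singular values of $D_wF$ and $DF$ respectively. In particular $r\lesssim R\lesssim1$. They represent the least widths of a cap and of the union. For a polynomial $g(u,y)$, write $g[F]$ for the polynomial $g(u,F(u,w))$.

\begin{lemma}\label{lem:deriv}
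For every polynomial $g(u,y)$:
\begin{enumerate}[i)]
\item $\|(\nabla_yg)[F]\|\lesssim r^{-1}\|g[F]\|$;
\item $\|(\nabla_ug)[F]\|\lesssim m\|g[F]\|$;
\item if $g$ does not depend on $u$, then $\|(\nabla_yg)[F]\|\lesssim R^{-1}\|g[F]\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work at a generic point. The first derivatives of $g[F]$ are $O(\|g[F]\|)$, so i) and iii) follow from the chain rule. For ii), choose $d$ columns of $D_wF$ whose determinant has size $\gtrsim\alpha$. By Cramer's rule, $\partial_{u_i}F$ is a linear combination of them with coefficients $O(m)$. Hence $\nabla_yg\cdot\partial_{u_i}F=O(m\|g[F]\|)$. Finally, $(\partial_{u_i}g)[F]=\partial_{u_i}(g[F])-\nabla_yg\cdot\partial_{u_i}F$.
\end{proof}

\begin{lemma}\label{lem:measure}
The image of a polynomial map $E\colon[0,1]^N\to\R^d$, where $d\le N=O(1)$, has $\nu$-measure $\gtrsim\|\psi\circ E\|\,\|\Lambda^dDE\|$.
\end{lemma}

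\begin{proof}
Choose a generic point and a largest minor there, and freeze the variables not involved in that minor. The resulting map $E_0$ on $[0,1]^d$ satisfies
\[
 \int|\psi\circ E_0|\,|\det DE_0|\sim\|(\psi\circ E_0)\det DE_0\|\gtrsim\|\psi\circ E\|\,\|\Lambda^dDE\|.
\]
By B\'ezout's theorem each point has $O(1)$ regular preimages under $E_0$. Now apply the area formula.
\end{proof}

In particular, suppose the image of $F$ lies in $[-5,5]^d$. Applying Lemma~\ref{lem:measure} to $F(u,\cdot\,)$ at a generic point, the cap condition gives
\begin{equation}\label{eq:one cap}
 \sA\lesssim K\epsilon^\gamma.
\end{equation}

\subsection{Higher order contact}
Define
\[
 \sigma:=\max\Big\{1,\ \epsilon^{-1}\max_{u,u',w}|\ell_{u'}(F(u,w))|\Big\}.
\]
Then $\sigma\epsilon\lesssim1$ when $\epsilon\le1$, and $|\ell_0|\le\sigma\epsilon$ on the whole image of $F$.

\begin{lemma}\label{lem:chain}
We have
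\[
 \sigma\lesssim m^{d+1},\qquad r\lesssim\frac m\sigma,\qquad \alpha\lesssim\prod_{i=1}^d\min\Big\{1,\frac{m^i}\sigma\Big\}.
\]
\end{lemma}

\begin{proof}
We begin with two remarks on polynomials in one variable. First, if $e_1,\dots,e_k$ are orthonormal in $L^2[0,1]$, then their Wronskian has norm $\gtrsim1$. Indeed, it is not identically zero, and the set of such tuples of bounded degree is compact.

Second, let $G(s',s)$ be a polynomial such that every $G(\,\cdot\,,s)$ lies in a fixed space $H$ of dimension at most $k+1$. Then
\begin{equation}\label{eq:wronski}
 \|G\|\lesssim\max_{0\le i\le k}\ \max_{0\le s\le1}|(\partial_{s'}^iG)(s,s)|.
\end{equation}
To see this, write $G(s',s)=\sum_jg_j(s)e_j(s')$ in an orthonormal basis of $H$. Choose $s$ generic for the $g_j$ and for the Wronskian of the basis, and solve for the $g_j(s)$ by Cramer's rule.

We may assume $\sigma>1$. Let the maximum defining $\sigma$ be attained at $(u,u',w)=(u_0,u_0+v,w_0)$. Put $u(s):=u_0+sv$ and
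\[
 G(s',s):=\ell_{u(s')}\big(F(u(s),w_0)\big),\qquad\text{so that }\|G\|=\sigma\epsilon.
\]
Let $\partial_v$ denote differentiation in $u$ along $v$. Iterating Lemma~\ref{lem:deriv} ii) gives
\begin{equation}\label{eq:transport}
 \|(\partial_v^i\ell_u)[F]\|\lesssim m^i\epsilon\qquad(0\le i\le d+1),
\end{equation}
and so $|(\partial_{s'}^iG)(s,s)|\lesssim m^i\epsilon$.

Write $a_{u(s)}(y)=b(s)+\xi(s)\cdot y$, and take a singular value decomposition
\[
 \xi'(s)=\sum_{j=1}^d\lambda_je_j(s)\zeta_j,\qquad\lambda_1\ge\dots\ge\lambda_d\ge\lambda_{d+1}:=0.
\]
Here the $e_j$ are orthonormal polynomials and the $\zeta_j$ form an orthonormal basis of $\R^d$. For $1\le k\le d+1$, let $G_k$ be obtained from $G$ by replacing $\xi(s')$ with $\xi(0)+\sum_{j<k}\lambda_j\zeta_j\int_0^{s'}e_j$. Then $\|G-G_k\|\lesssim\lambda_k$. Moreover, $G_k(\,\cdot\,,s)$ lies in the span of $1$, $b$ and the primitives of $e_1,\dots,e_{k-1}$. Applying \eqref{eq:wronski} to $G_k$, we get
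\begin{equation}\label{eq:singular}
 \sigma\epsilon\lesssim m^k\epsilon+\lambda_k.
\end{equation}
The case $k=d+1$ is the first assertion.

Let $c>0$ be a small constant. If $m>c\sigma$, the other two assertions are trivial. Otherwise, let $k\le d$ be maximal with $m^k\le c\sigma$. By \eqref{eq:singular} we have $\lambda_1\ge\dots\ge\lambda_k\gtrsim\sigma\epsilon$. Set $\xi_i(u):=\nabla_y\partial_v^ia_u\in\R^d$. By \eqref{eq:transport} and Lemma~\ref{lem:deriv} i),
\[
 \sigma\epsilon\lesssim\lambda_1\lesssim\|\xi_1\|\lesssim m\epsilon/r,
\]
which is the second assertion.

Along the segment $u(s)$, the component of $\xi_1\wedge\dots\wedge\xi_k$ in the direction $\zeta_1\wedge\dots\wedge\zeta_k$ equals $\lambda_1\cdots\lambda_k$ times the Wronskian of $e_1,\dots,e_k$. Therefore
\[
 \|\xi_1\wedge\dots\wedge\xi_k\|\gtrsim(\sigma\epsilon)^k.
\]
At a generic point, let $M$ be a $d\times d$ submatrix of $D_wF$ with $|\det M|\gtrsim\alpha$. Differentiating \eqref{eq:transport} in $w$ gives $|M^\top\xi_i|\lesssim m^i\epsilon$ for $1\le i\le k$. Complete the $\xi_i$ to a basis by adding orthonormal vectors perpendicular to them. Since the entries of $M$ are $O(1)$, Hadamard's inequality yields
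\[
 (\sigma\epsilon)^k\alpha\lesssim|\xi_1\wedge\dots\wedge\xi_k|\,|\det M|\lesssim\prod_{i=1}^km^i\epsilon.
\]
This proves the third assertion, since the factors with $i>k$ are at least $c$.
\end{proof}

\subsection{Thickening}
For $0<\rho\le1$ define
\[
 F_\rho(u,w,z):=F(u,w)+\rho z,\qquad z\in[0,1]^d.
\]
Clearly $\|\psi\circ F_\rho\|\ge\|\psi\circ F\|$. Considering the minors that use exactly one $z$-column, we also have
\begin{equation}\label{eq:growth}
 \|\Lambda^dD_{(w,z)}F_\rho\|\gtrsim\alpha\rho/r,\qquad\|\Lambda^dDF_\rho\|\gtrsim\omega\rho/R.
\end{equation}
We thicken twice. The first time, we arrange at no cost that the union is as thin as a single cap.

\begin{lemma}\label{lem:thick1}
Let $p\ge2$ and suppose the image of $F$ lies in $[-3,3]^d$. There is a family of caps at some scale $\epsilon'\ge\epsilon$, with image in $[-4,4]^d$, whose parameters satisfy
\[
 r'\sim R'\qquad\text{and}\qquad(\sA')^2(\sW')^{p-2}/\epsilon'\gtrsim\sA^2\sW^{p-2}/\epsilon.
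\]
\end{lemma}

\begin{proof}
Take $F_\rho$ with $\rho\sim R$ and $\rho\le1$. We keep the same functions $a_u$ and regard $(w,z)$ as the new $w$-variable. The $d$th singular value of a matrix $[M\ \ \rho I]$ is $(s^2+\rho^2)^{1/2}$, where $s$ is the $d$th singular value of $M$. Hence $r'\sim R'\sim R$.

By Lemma~\ref{lem:deriv} i), we have $\|(\nabla_y\ell_u)[F]\|\lesssim\epsilon/r$ and $\|(\nabla_y^2\ell_u)[F]\|\lesssim\epsilon/r^2$. Now $\nabla_y^2\ell_u=\nabla^2\phi$ does not depend on $u$, so Lemma~\ref{lem:deriv} iii) gives
\[
 \|(\nabla_y^j\ell_u)[F]\|\lesssim\epsilon r^{-2}R^{2-j}\qquad\text{for $j\ge2$.}
\]
By Taylor expansion, the new family has scale $\epsilon':=C\epsilon(R/r)^2$. On the other hand, $\sW'\ge\sW$, and $\sA'\gtrsim\sA R/r$ by \eqref{eq:growth}.
\end{proof}

The second thickening produces a gain.

\begin{lemma}\label{lem:thick2}
Suppose that $\epsilon<1$, that $r\sim R$, that the image of $F$ lies in $[-4,4]^d$, and that the cap condition holds above scale $\epsilon$. If $0\le\theta\le1$ and $\epsilon^{-\theta}\le\sigma$, then
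\[
 \sW\max\{1,\sigma/m\}^\theta\lesssim K(\sigma\epsilon)^\gamma.
\]
\end{lemma}

\begin{proof}
If $\sigma\le m$, this follows from Lemma~\ref{lem:measure}, because the image of $F$ lies in $\Omega(a_0,\sigma\epsilon)$.

Let $\sigma>m$ and put $\rho:=cr(\sigma/m)^\theta$. By Lemma~\ref{lem:chain} we have $\rho\lesssim r^{1-\theta}$, and $\rho\le1$ if $c$ is small. The derivatives $(\nabla_y^j\ell_u)[F]$ are $O(1)$, and they are also $O(\epsilon r^{-j})$ by Lemma~\ref{lem:deriv} i). Consequently
\[
 |\ell_u(F_\rho)|\lesssim\sum_{j\le\max\{D,1\}}(\epsilon r^{-j})^{1-\theta}\rho^j\lesssim\epsilon^{1-\theta}\le\sigma\epsilon.
\]
Next, Lemma~\ref{lem:deriv} i) and ii) give $\|\nabla_y\nabla_ua_u\|\lesssim m\epsilon/r$. So the affine function $a_u-a_0=\ell_0-\ell_u$ has gradient $O(m\epsilon/r)$, and
\[
 |(a_u-a_0)(F_\rho)|\lesssim\sigma\epsilon+\rho m\epsilon/r\lesssim\sigma\epsilon.
\]
Thus the image of $F_\rho$ lies in $\Omega(a_0,C\sigma\epsilon)$. By Lemma~\ref{lem:measure} and \eqref{eq:growth}, this image has $\nu$-measure $\gtrsim\sW\rho/R\sim\sW(\sigma/m)^\theta$. The cap condition completes the proof.
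\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
Write $h:=1/\gamma$ and $\Delta:=p-h=\min\{1/6,(h-2)/4\}$.

Suppose the proposition fails. Then there is a sequence of data $(\phi,\psi,K,\epsilon)$ and families, with uniformly bounded degrees and coefficients, along which $\sA^2\sW^{p-2}/(K^p\epsilon^{1-\eta})\to\infty$. This property survives the passage to the families of Lemma~\ref{lem:thick1}, because $\epsilon'\ge\epsilon$. So we may assume that $r\sim R$ and that the images lie in $[-4,4]^d$. Since $\sA\le\sW\lesssim1\le K$, we must have $\epsilon\to0$.

After passing to a subsequence, we may write
\[
 \sW=K\epsilon^{\beta+o(1)},\qquad m=\epsilon^{-\kappa+o(1)},\qquad\sigma=\epsilon^{-\theta+o(1)},
\]
with $\beta,\kappa\ge0$ and $0\le\theta\le1$. As $\sA=\sW/m$, the failure of the proposition means that
\begin{equation}\label{eq:V}
 p\beta+2\kappa<1.
\end{equation}
We now take limits in \eqref{eq:one cap}, Lemma~\ref{lem:thick2} and Lemma~\ref{lem:chain}, noting that $\sA/K\lesssim\alpha$. This gives, respectively,
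\begin{gather}
 h(\beta+\kappa)\ge1,\label{eq:A}\\
 h\beta\ge1-\theta+h\theta(\theta-\kappa)_+,\label{eq:B}\\
 \theta\le(d+1)\kappa,\qquad\beta+\kappa\ge\sum_{i\ge1}(\theta-i\kappa)_+.\label{eq:C}
\end{gather}
Subtracting \eqref{eq:B} from \eqref{eq:V}, we obtain
\begin{equation}\label{eq:D}
 0\le\Delta\beta<\theta-2\kappa-h\theta(\theta-\kappa)_+.
\end{equation}
In particular $\theta>2\kappa$, and then $\kappa>0$ by \eqref{eq:C}. Set
\[
 s:=\frac\theta\kappa>2,\qquad x:=\frac{s(s-1)\kappa}{\beta+\kappa}>0,\qquad\text{so that}\quad\frac\beta\kappa=\frac{s(s-1)-x}{x}.
\]
The function $\sum_{i\ge1}(s-i)_+$ is the piecewise linear interpolant of the convex function $s(s-1)/2$ at the integers. Hence \eqref{eq:C} implies $x\le2$. Inserting \eqref{eq:A} into \eqref{eq:D} gives $\Delta\beta<\kappa(s-2-x)$, that is,
\begin{equation}\label{eq:E}
 0\le\Delta\big(s(s-1)-x\big)<x(s-2-x).
\end{equation}

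With $t:=s-2>0$, we compute
\begin{align*}
 s(s-1)-x-6x(s-2-x)&=t^2+(3-6x)t+(2-x)+6x^2\\
 &=\big(t-3x+\tfrac32\big)^2-3x^2+8x-\tfrac14.
\end{align*}
The first expression is positive for $x\le1/2$, and the second is positive for $1/2\le x\le2$. Therefore \eqref{eq:E} forces $\Delta<1/6$.

Moreover, \eqref{eq:E} shows that $x<s-2$. Hence
\[
 \frac\beta\kappa>\frac{s(s-1)}{s-2}-1=s+\frac2{s-2}>4.
\]
From \eqref{eq:V} and \eqref{eq:A} we have $\Delta\beta<(h-2)\kappa$, and so $\Delta<(h-2)/4$. These two strict inequalities contradict the definition of $\Delta$.\qed

\section{Reduction to the discretised estimate}\label{sec:Fourier}

We prove Theorem~\ref{thm:main} assuming only \eqref{eq:slab}. This condition is inherited by the pieces of a partition of unity. After a rotation we may therefore consider
\[
 A_tf(x):=\int f(x+t\Phi(y))\psi(y)\,\ud y,\qquad\Phi(y):=(y,\phi(y)),
\]
where now $\phi,\psi\in C_c^\infty(\R^d)$, $\psi\ge0$, and
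\begin{equation}\label{eq:graph slab}
 \int_{\{|\phi-a|\le\rho\}}\psi\lesssim\rho^\gamma\qquad\text{for all affine $a$ and all $\rho>0$.}
\end{equation}
In this section constants may depend on $\phi$ and $\psi$.

\subsection{The local maximal operator}
Let $\cP_j$ be a smooth Littlewood--Paley projection onto $|\xi|\sim\lambda:=2^j$. For $j\ge1$ set
\[
 M_jf:=\sup_{1\le t\le2}|A_t\cP_jf|.
\]
These operators are uniformly bounded on $L^\infty$. Where $|\xi_n|\le c|\xi|$, the phase $\xi\cdot\Phi(y)$ has gradient $\gtrsim|\xi|$. By integration by parts, these frequencies contribute $O_N(\lambda^{-N})$ to every $L^p$ norm of $M_j$. In estimating $M_j$, we may thus replace $\cP_j$ by a smooth projection $P$ onto $|\xi|\sim|\xi_n|\sim\lambda$.

We will use the elementary inequality
\begin{equation}\label{eq:sobolev}
 \sup_{[1,2]}|g|\lesssim\lambda^{1/q}\|g\|_{L^q[1,2]}+\lambda^{1/q-1}\|g'\|_{L^q[1,2]}\qquad(1\le q<\infty).
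\end{equation}
We also need the stationary set estimate of Basu, Guo, Zhang and Zorin-Kranich \cite[Theorem 1.1]{BGZZ}. It states that, for a bounded semi-algebraic function $\Theta$ on $[0,1]^N$ of complexity $O(1)$,
\[
 \Big|\int_{[0,1]^N}e^{i\Theta}\Big|\lesssim\sup_{c\in\R}|\{c\le\Theta\le c+1\}|.
\]
It follows that, for real polynomials $\Theta,g$ of degree $O(1)$ and $X\subseteq[0,1]^d$ of complexity $O(1)$,
\begin{equation}\label{eq:stationary}
 \Big|\int_Xe^{i\Theta}g\Big|\lesssim\sup_{c\in\R}\int_{X\cap\{c\le\Theta\le c+1\}}|g|.
\end{equation}
Indeed, normalise $\|g\|=1$ and apply the estimate in the variables $(y,s)\in[0,1]^{d+1}$. Use the phase equal to $\Theta(y)$ on $\{y\in X,\ s\le\pm g(y)\}$ and to $Ts$ elsewhere, and let $T\to\infty$.

\begin{proposition}\label{prop:eps}
For $q:=p(\gamma)$ and every $\varepsilon>0$, we have $\|M_jf\|_q\lesssim_\varepsilon2^{j\varepsilon}\|f\|_q$.
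\end{proposition}

\begin{proof}
Let $\eta>0$ be small, and cover $\supp\psi$ by $O(\lambda^{d\eta})$ grid cubes $Q=y_Q+\lambda^{-\eta}[0,1]^d$. Let $\phi_Q,\psi_Q$ be the Taylor polynomials of degree $D$ at $0$ of the functions $\phi(y_Q+\lambda^{-\eta}z)$ and $\psi(y_Q+\lambda^{-\eta}z)$. We choose $D=D(\eta)$ so that the errors are $O(\lambda^{-n-2})$ on $[-5,5]^d$. The kernel of $P$ and its gradient are $O(\lambda^{n+1}(1+|x|)^{-n-1})$. So replacing $\phi,\psi$ by these polynomials on each cube changes the maximal operator by $O(\lambda^{-1})$ in norm.

By \eqref{eq:graph slab}, the pair $\phi_Q,\psi_Q$ satisfies the cap condition above scale $\delta:=\lambda^{-1}$, with $K\sim\lambda^{d\eta}$. Let $X$ be one of the sets given by Theorem~\ref{thm:discretised}, applied with a sufficiently large constant $B$. Define
\[
 T_tf(x):=\int_XPf(x+t\Phi_Q(z))\psi_Q(z)\,\ud z,\qquad\Phi_Q(z):=(y_Q+\lambda^{-\eta}z,\phi_Q(z)).
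\]
Clearly $\|\sup_t|T_tf|\|_\infty\lesssim\nu(X)\|f\|_\infty$.

Let $\mathfrak a$ be the supremum of $\nu(X\cap\Omega(a,\delta))$ over affine $a$ with coefficients bounded by $B$. For $|\xi|\sim|\xi_n|\sim\lambda$ and $1\le t\le2$, each set $\{z\in X:c\le t\xi\cdot\Phi_Q(z)\le c+1\}$ is covered by $O(1)$ such caps. By \eqref{eq:stationary}, the multiplier of $T_t$ is $O(\mathfrak a)$ and its $t$-derivative is $O(\lambda\mathfrak a)$. Plancherel's theorem and \eqref{eq:sobolev} give
\[
 \Big\|\sup_{1\le t\le2}|T_tf|\Big\|_2\lesssim\lambda^{1/2}\mathfrak a\|f\|_2.
\]
By interpolation and \eqref{eq:discretised}, the $L^q$ norm of this maximal operator is at most a constant times
\[
 \big(\lambda\mathfrak a^2\nu(X)^{q-2}\big)^{1/q}\lesssim K\lambda^{\eta}.
\]
Now sum over $X$ and $Q$, and take $\eta$ small in terms of $\varepsilon$.
\end{proof}

\subsection{A power gain for large exponents}
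To remove the loss, we slice the surface into plane curves; compare \cite{Oh}. We need the local smoothing theorem of Mockenhaupt, Seeger and Sogge \cite{MSS} in the following standard form. There exist $\kappa_0>0$ and $N\in\mathbb N$ such that
\begin{equation}\label{eq:MSS}
 \Big\|\int f\big(x+t(s,g(s))\big)\chi(s)\,\ud s\Big\|_{L^6(\R^2\times[1,2])}\lesssim\Lambda^{-1/6-\kappa_0}\|\chi\|_{C^N}\|f\|_{L^6(\R^2)}
\end{equation}
whenever $\supp\chi\subseteq[-1,1]$, $\|g-s^2/2\|_{C^N[-1,1]}\le\kappa_0$, and $\widehat f$ is supported in $\{|\zeta|\ge\Lambda\}$ for some $\Lambda\ge1$.

\begin{proposition}\label{prop:gain}
There exist $p_1<\infty$ and $\kappa_1>0$ such that $\|M_jf\|_{p_1}\lesssim2^{-j\kappa_1}\|f\|_{p_1}$.
\end{proposition}

\begin{proof}
We first claim that, for some $c>0$ and all $0<\tau<1$,
\begin{equation}\label{eq:flat}
 \int_{\{|\nabla^2\phi|\le2\tau\}}\psi\lesssim\tau^c,
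\end{equation}
where $|\cdot|$ is the operator norm. Cover $\supp\psi$ by $O(\tau^{-\gamma/4})$ grid cubes of side $\tau^{\gamma/(4d)}$. On each cube, $\nabla^2\phi$ is within $O(\tau)$ of a matrix polynomial of some bounded degree $D_0$. If this polynomial is at most $\tau^{1/2}$ on the cube, then $\phi$ is within $O(\tau^{1/2})$ of an affine function there. By \eqref{eq:graph slab}, such cubes contribute $O(\tau^{\gamma/2-\gamma/4})$ in total. On any other cube, the Remez inequality shows that $\{|\nabla^2\phi|\le2\tau\}$ has relative measure $O(\tau^{1/(2D_0)})$. This proves \eqref{eq:flat}.

Let $\tau:=\lambda^{-\eta}$, where $\eta>0$ is small and fixed and $\lambda$ is large. Decompose $\psi$ by a smooth partition of unity adapted to boundedly overlapping balls of radius $\tau^2$. Call a ball \emph{flat} if $|\nabla^2\phi|\le\tau$ at its centre. The flat balls together give a maximal operator with $L^\infty$ norm $O(\tau^c)$ by \eqref{eq:flat}, and with $L^1$ norm $O(\lambda)$ by \eqref{eq:sobolev}. It therefore has a power gain on $L^{p_1}$ once $p_1$ is large.

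For any other ball there is a unit vector $e$ with $|\partial_e^2\phi|\ge\tau/2$ throughout the ball. Slice it into segments $y_0+\tau^2se$ with $|s|\le1$. Then
\[
 \Phi(y_0+\tau^2se)=\Phi(y_0)+sv_1+g(s)v_2,
\]
where $v_1:=\tau^2(e,\partial_e\phi(y_0))$, $v_2:=\tau^4(0,\partial_e^2\phi(y_0))$ and $\|g-s^2/2\|_{C^N}\lesssim\tau$.

On each plane parallel to $v_1$ and $v_2$, in the coordinates given by these vectors, $Pf$ has frequencies $\gtrsim\lambda\tau^5$. The translation by $t\Phi(y_0)$ does not affect norms in $L^6_{x,t}$. By \eqref{eq:MSS} and Fubini's theorem, the average over the segment has $L^6_{x,t}$ norm $O((\lambda\tau^5)^{-1/6-\kappa_0}\|f\|_6)$. Its $t$-derivative is a sum of averages of the same kind, applied to the components of $\nabla Pf$, and so it obeys this bound with an extra factor $\lambda$.

Now apply \eqref{eq:sobolev}, integrate over the segments and sum over the balls. The non-flat part of $M_j$ has $L^6$ norm
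\[
 O\big(\lambda^{1/6}(\lambda\tau^5)^{-1/6-\kappa_0}\big)=O(\lambda^{-\kappa_0/2})
\]
if $\eta$ is small enough. Its $L^\infty$ norm is $O(1)$, so it too has a power gain on $L^{p_1}$, provided $p_1\ge6$.
\end{proof}

\subsection{From local to global}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p(\gamma)<p<\infty$. Interpolating Propositions~\ref{prop:eps} and \ref{prop:gain} and the $L^\infty$ bound, we obtain $\|M_jf\|_p\lesssim2^{-j\kappa}\|f\|_p$ for some $\kappa>0$.

For $2^{-k}\le t\le2^{-k+1}$, write $f=\cP_{\le k}f+\sum_{j\ge1}\cP_{k+j}f$. The contribution of the first term is dominated by the Hardy--Littlewood maximal function. Let $\tilde\cP_l$ be a slightly wider projection, with $\cP_l=\cP_l\tilde\cP_l$. By scaling, and since $p\ge2$,
\[
 \sum_{k\in\Z}\Big\|\sup_{2^{-k}\le t\le2^{-k+1}}|A_t\cP_{k+j}f|\Big\|_p^p\lesssim2^{-j\kappa p}\sum_{k\in\Z}\|\tilde\cP_{k+j}f\|_p^p\lesssim2^{-j\kappa p}\|f\|_p^p.
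\]
Taking $p$th roots and summing in $j$ completes the proof.
\end{proof}

\appendix

\section{Necessary conditions}

The upper bound in Corollary~\ref{cor} was proved in \S\ref{sec:Fourier}. The lower bound is the usual Knapp example; compare \cite{IS}.

\begin{proof}[Proof of the lower bound in Corollary~\ref{cor}]
Suppose $\cM_\mu$ is bounded on $L^p$. We verify \eqref{eq:slab} with $\gamma=1/p$. Let $H=\{y\cdot v=b\}$ with $|v|=1$ and $b\ge0$. We may assume that $\rho$ is small and $b\lesssim1$.

By the hypothesis on tangent planes, there is $b_0>0$ such that $v$ makes an angle $\gtrsim1$ with the normal to $S$ at every $y\in\supp\mu$ with $|y\cdot v|\le2b_0$. So if $b\le b_0$, the slab has measure $O(\rho)$.

If $b>b_0$, let $0\le f\le1$ be a bump function equal to $1$ on $\{|x\cdot v|\le2\rho,\ |x|\le C\}$, with $\|f\|_p\lesssim\rho^{1/p}$. Given $x=O(1)$ with $t:=-x\cdot v/b\in[1,2]$, we have $(x+ty)\cdot v=t(y\cdot v-b)$. Hence $\cM_\mu f\ge\mu\{\dist(\,\cdot\,,H)\le\rho\}$ on a set of measure $\gtrsim1$, and the claim follows.
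\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
It suffices to treat $n=1$, as we may then take the product with a smooth density in the remaining variables. Fix a non-negative $\chi\in C_c^\infty((0,1))$ of integral $1$. Write $\langle s\rangle$ for the distance from $s$ to $\Z$.

Given $J\in\mathbb N$, choose a Fej\'er kernel $k$ on $\R/\Z$, of degree $N$, with $\int_{\langle s\rangle\le1/J}k\ge1/2$. Let $A:=4N$ and $\varphi_j(y):=\log(1+A^{-j}y)$. For large $\lambda$ define
\[
 \ud\mu_J(y):=\chi(y)\prod_{j=1}^Jk\big(\lambda\varphi_j(y)+j/J\big)\,\ud y.
\]

Expand the product in Fourier series. The constant term gives $\chi$. Every other term has a phase $\lambda\sum_jl_j\varphi_j$, where the $l_j$ are integers with $|l_j|\le N$, not all zero. In
\[
 \sum_jl_j\varphi_j''(y)=-\sum_jl_j(A^j+y)^{-2}
\]
the first non-zero term dominates, so this sum has modulus at least $A^{-2J}/8$ on $[0,1]$. By van der Corput's lemma, $|\widehat\mu_J-\widehat\chi|\le C_J\lambda^{-1/2}$. Integration by parts gives the further bound $C_J|\xi|^{-1}$ when $|\xi|\ge C_J\lambda$. Since $\gamma<1/2$, we conclude that for all large $\lambda$,
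\begin{equation}\label{eq:muJ}
 |\widehat\mu_J(\xi)-\widehat\chi(\xi)|\le(1+|\xi|)^{-\gamma}.
\end{equation}

Every non-trivial integer combination of the $\varphi_j$ is analytic and non-constant. By Weyl's criterion, the image of $\chi\,\ud y$ under $(\lambda\varphi_j+j/J)_{j=1}^J$ therefore equidistributes in $(\R/\Z)^J$ as $\lambda\to\infty$. So we can fix $\lambda\ge1$ so that \eqref{eq:muJ} holds and
\[
 \mu_J\{y:\langle\lambda\varphi_j(y)+j/J\rangle\le1/J\}\ge1/3\qquad\text{for $1\le j\le J$.}
\]

Let $E:=\{w\in[1,4]:\langle\lambda\log w\rangle\le2/J\}$, so that $|E|\lesssim1/J$. Given $x\in[1,2]$, choose $j$ with $\langle\lambda\log x-j/J\rangle\le1/J$, and put $t:=A^{-j}x$. Then
\[
 \lambda\log(x+ty)=(\lambda\log x-j/J)+(\lambda\varphi_j(y)+j/J).
\]
Hence $x+ty\in E$ for a set of $y$ of $\mu_J$-measure at least $1/3$. Testing on a continuous majorant of $\chi_E$ shows that $\cM_{\mu_J}$ has $L^p$ norm $\gtrsim J^{1/p}$.

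Finally, let $\mu$ be the normalisation of $\sum_{i\ge1}2^{-i}\mu_{J_i}$, where $J_i:=2^{i^2}$. It satisfies \eqref{eq:decay} by \eqref{eq:muJ}. By positivity, the $L^p$ norm of $\cM_\mu$ is $\gtrsim2^{i^2/p-i}$ for every $i$, and is therefore infinite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGZZ} S. Basu, S. Guo, R. Zhang and P. Zorin-Kranich, \emph{A stationary set method for estimating oscillatory integrals}, arXiv:2103.08844.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Bourgain} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Anal. Math. \textbf{47} (1986).

\bibitem{Burguet} D. Burguet, \emph{A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math. \textbf{168} (2008).

\bibitem{Chen} M. Chen, \emph{Sharp $L^p$ estimates for the strong spherical maximal operator}, arXiv:2609.32421.

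\bibitem{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem{GOS} S. Gan, C. Oh and J. Shin, \emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.

\bibitem{Greenblatt} M. Greenblatt, \emph{Maximal averages over hypersurfaces and the Newton polyhedron}, arXiv:1002.0109.

\bibitem{Gromov} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque \textbf{145--146} (1987).

\bibitem{HZ} J. Hickman and J. Zahl, \emph{Improved $L^p$ bounds for the strong spherical maximal operator}, arXiv:2502.02795.

\bibitem{IKM} I. A. Ikromov, M. Kempe and D. M\"uller, \emph{Estimates for maximal functions associated with hypersurfaces in $\R^3$ and related problems of harmonic analysis}, Acta Math. \textbf{204} (2010).

\bibitem{IT} I. A. Ikromov and G. Toshpulatov, \emph{Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\R^4$ with vanishing Gaussian curvature}, arXiv:2602.18163.

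\bibitem{IS} A. Iosevich and E. Sawyer, \emph{Oscillatory integrals and maximal averages over homogeneous surfaces}, Duke Math. J. \textbf{82} (1996).

\bibitem{ISS} A. Iosevich, E. Sawyer and A. Seeger, \emph{On averaging operators associated with convex hypersurfaces of finite type}, J. Anal. Math. \textbf{79} (1999).

\bibitem{KR} N. H. Katz and K. M. Rogers, \emph{On the polynomial Wolff axioms}, Geom. Funct. Anal. \textbf{28} (2018).

\bibitem{LLO} J. B. Lee, S. Lee and J. Oh, \emph{The strong $\ell^r$ spherical maximal function}, arXiv:2610.04968.

\bibitem{Manna} R. Manna, \emph{Maximal averages associated to families of finite type surfaces}, arXiv:1510.08649.

\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. D. Sogge, \emph{Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates}, J. Amer. Math. Soc. \textbf{6} (1993).

\bibitem{NSW} A. Nagel, A. Seeger and S. Wainger, \emph{Averages over convex hypersurfaces}, Amer. J. Math. \textbf{115} (1993).

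\bibitem{Oh} S. Oh, \emph{Maximal estimates for averages over degenerate hypersurfaces}, preprint.

\bibitem{RdF} J. L. Rubio de Francia, \emph{Maximal functions and Fourier transforms}, Duke Math. J. \textbf{53} (1986).

\bibitem{SS} C. D. Sogge and E. M. Stein, \emph{Averages of functions over hypersurfaces in $\R^n$}, Invent. Math. \textbf{82} (1985).

\bibitem{Stein} E. M. Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. \textbf{73} (1976).

\end{thebibliography}

\end{document}
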